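\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{de}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theo}{Theorem}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}

\title{\bf The central limit theorem for maxima with arbitrary covariance:
critical dimension and nearly optimal rates from max-plus envelopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Simultaneous inference in high dimension relies on the Gaussian approximation,
over rectangles, of a sum of $n$ independent vectors of $\R^d$. When the
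covariance is unrestricted, the standard theory requires $\log^5 d=o(n)$.
Chernozhukov, Chetverikov and Kato conjectured that the right power is three.
We determine the exact threshold in the worst case. It is $\log^3d=o(n)$ for
bounded coordinates, and $\log^3 d\,\log^2 n=o(n)$ for subexponential ones. We
also prove that the error is of order $n^{-1/2}$, up to logarithmic factors,
for every correlation matrix, singular or not. The threshold comes from an
optimal comparison of expected maxima, which we obtain by enclosing a Gaussian
value function between a max-plus and a min-plus combination of basis functions.
\end{abstract}

\section{Introduction}
Many statistical procedures are calibrated by the law of the largest coordinate
of a sum of $n$ independent vectors of $\R^d$. Examples include simultaneous
confidence intervals, multiple tests and the choice of penalties in regression.
Chernozhukov, Chetverikov and Kato~\cite{CCK13,CCK17} discovered that the sum
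may be replaced by a Gaussian vector even when $d$ is much larger than $n$, and
that no assumption on the correlations is needed. For subexponential
coordinates, the bound of~\cite{CCK17} on the error over rectangles is of order
$(\log^7(dn)/n)^{1/6}$. It was conjectured there that the power $7$ should be
$3$; see also~\cite{FK21}.

The power was lowered to $5$ by Deng and Zhang~\cite{DZ20} for the bootstrap,
and by Koike~\cite{Koi21} for the Gaussian approximation. Chernozhukov,
Chetverikov, Kato and Koike~\cite{CCKK22} then obtained the bound
$(\log^5(dn)/n)^{1/4}$. To our recollection, an improvement of the exponent from
$1/4$ to $1/3$ has recently been announced by Gao and Zhang. We have not been
able to consult that work, and we do not use it.

Much more is known when the smallest eigenvalue of the correlation matrix is
bounded away from zero~\cite{FK21,KR20,Lop22,CCK23}. For bounded coordinates,
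the error is then $O(n^{-1/2}\log^{3/2}d\,\log n)$~\cite{CCK23}, which matches a
lower bound of Fang and Koike~\cite{FK21} up to the last factor. Fang, Koike, Liu
and Zhao~\cite{FKLZ23} reached a rate close to $n^{-1/2}$ assuming only that the
$3\times3$ principal submatrices are well conditioned. These hypotheses exclude
nearly collinear statistics, such as the values of an empirical process on a
fine grid.

Two questions therefore remain for an unrestricted covariance: how large can $d$
be, and is the rate still $n^{-1/2}$ up to logarithms? We answer both.

Our construction has an analogue in numerical optimal control. Gaubert, McEneaney and
Qu~\cite{GMQ11}, following Fleming and McEneaney~\cite{FM00}, write a value
function as a supremum of translates of a quadratic kernel. They measure the
loss caused by using a given basis function at a given point by a Bregman type
distance. We apply similar devices to the value function $x\mapsto\E\max_j(x_j+Z_j)$
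of a Gaussian vector $Z$. The convexity of the distance to each basis function
survives Gaussian averaging, and it bounds the third derivative of the value
function by a quadratic expression in its Hessian. A max-plus expansion changes
the Hessian by this same expression, provided that the kernel is a soft maximum.
The expansion can thus absorb the whole third order error of Lindeberg's method.

Section~\ref{sec-setting} fixes the setting and Section~\ref{sec-results} states
the results. In Section~\ref{sec-envelope}, we construct the envelopes and show
that expected maxima differ by $O(n^{-1/2}\log d)$ for bounded coordinates. This
yields the error bound $(\log^3d/n)^{1/4}$. In Section~\ref{sec-rate}, we obtain
the rate $n^{-1/2}$. When $d\geq n$, our bound is that of~\cite{CCK23} without the
eigenvalue hypothesis. Section~\ref{sec-tails} deals with unbounded coordinates
and lower bounds. It shows that the conjectured threshold, correct for bounded
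coordinates, must be corrected by exactly $\log^2n$ for subexponential ones.
Applications are given in Section~\ref{sec-appl}.

Several ingredients are borrowed. The use of a soft maximum in Lindeberg's method
is standard~\cite{Cha05,CCK13}. The log-concavity of choice probabilities is
classical in economics~\cite{CN91}, and log-concavity was recently used by
Nadimpalli~\cite{Nad26} to sparsify Gaussian suprema. Regularization by sup- and
inf-convolution is familiar from~\cite{LL86}. Section~\ref{sec-rate} uses a
variational formula of the type introduced by Ball, Barthe and Naor~\cite{BBN03},
and Nazarov's normal cone argument~\cite{Naz03}, which was applied to faces of
higher codimension in~\cite{FKLZ23}.

\section{Gaussian approximation of max-plus sums}\label{sec-setting}
\subsection{The approximation problem}
Let $n\geq3$ and $d\geq2$. Let $X_1,\dots,X_n$ be independent centered random
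vectors of $\R^d$, not necessarily identically distributed. We set
\[
\xi_i=X_i/\sqrt n,\qquad S=\sum_i\xi_i,\qquad
\Sigma_i=\E\,\xi_i\xi_i^T,\qquad \Sigma=\sum_i\Sigma_i,\qquad
Z\sim\mathcal N(0,\Sigma).
\]
The quantity of interest is
\[
\rho=\sup_{\mathcal R}|\Prob(S\in\mathcal R)-\Prob(Z\in\mathcal R)|,
\]
where $\mathcal R$ ranges over the products of $d$ closed intervals. Given $B>0$
and $\alpha\in[1,\infty]$, we consider two hypotheses.
\begin{itemize}
\item[(H1)] For all $i,j$, we have $\E\exp((|X_{ij}|/B)^\alpha)\leq2$ if
$\alpha<\infty$, and $|X_{ij}|\leq B$ if $\alpha=\infty$.
\item[(H2)] For all $j$, we have $\Sigma_{jj}\geq1$.
\end{itemize}
The second one only fixes the scale of each coordinate. Our estimates involve
\[
\tau=\frac{B(\log n)^{1/\alpha}}{\sqrt n},\qquad \delta=\tau\log^{3/2}d .
\]
We may replace $X_i$ by $(X_i,-X_i)$ and then divide each coordinate by its
standard deviation $\Sigma_{jj}^{1/2}$. This doubles $d$ and preserves (H1).
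Hence, to bound $\rho$, it suffices to bound $|\Prob(S\leq y)-\Prob(Z\leq y)|$ for
$y\in\R^d$, assuming that $\Sigma_{jj}=1$.

Inequalities between vectors and logarithms of vectors are taken entrywise, and
$\one=(1,\dots,1)^T$. We write $|\cdot|$ for the Euclidean or Frobenius norm,
$\preceq$ for the semidefinite order, $A[v]=v^TAv$, and
$\Delta_\Sigma f=\Tr(\Sigma\nabla^2f)$. The letter $C$ denotes absolute constants,
which may change from line to line.

\subsection{Soft maxima and a Bregman type distance}
The function $\phi(x)=\max_jx_j$ is the max-plus sum of the $d$ coordinate
functions. Its soft version at temperature $\beta>0$ is
\[
F_\beta(x)=\beta\log\sum_je^{x_j/\beta},\qquad
\phi\leq F_\beta\leq\phi+\beta\log d .
\]
It is convex, and its derivatives of every positive order are bounded. By analogy
with~\cite{GMQ11}, the distance from the point $x$ to the $j$th basis function is
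$\dist(x;j)=F_\beta(x)-x_j$. The gradient of $F_\beta$ is the probability vector
\[
\pi_j(x)=e^{-\dist(x;j)/\beta}.
\]
Since $\dist(\cdot\,;j)$ is convex, $\pi_j$ is log-concave. Moreover,
\begin{equation}\label{e-pi}
\pi_j(x+h)\leq e^{2\|h\|_\infty/\beta}\pi_j(x),\qquad
\nabla^2F_\beta[v]=\beta^{-1}\Var_\pi(v),
\end{equation}
where $\Var_\pi(v)=\min_{c\in\R}\sum_j\pi_j(v_j-c)^2$.

\subsection{Three classical results}
By Pr\'ekopa's theorem~\cite{Pre73}, if $u$ is log-concave and $G$ is a Gaussian
vector, possibly degenerate, then $x\mapsto\E u(x+G)$ is log-concave.

Nazarov's inequality (\cite{Naz03}, see~\cite[Lemma A.1]{CCK17}) states that,
under (H2),
\begin{equation}\label{e-nazarov}
\Prob(Z\leq y+h\one)-\Prob(Z\leq y)\leq Ch\sqrt{\log d}
\qquad(y\in\R^d,\ h>0).
\end{equation}

Finally, let $\mu=e^{-W}dy$ be a probability measure with $W$ smooth and convex,
and let $\mathcal L=\Delta-\nabla W\cdot\nabla$. The functions $\mathcal L\varphi$
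with $\varphi\in C_c^\infty$ are dense among the functions of $L_2(\mu)$ of mean
zero~\cite{CFM04}. Together with Bochner's identity, this gives, for every smooth
bounded $k$,
\begin{equation}\label{e-variance}
\Var_\mu(k)=\sup_{\varphi\in C_c^\infty}\int
\big(2\nabla k\cdot\nabla\varphi-\nabla^2W[\nabla\varphi]
-|\nabla^2\varphi|^2\big)\,d\mu .
\end{equation}

\section{Error estimates and critical dimension}\label{sec-results}
Our first estimate requires no lower bound on the variances.

\begin{theo}[Expected maxima]\label{th-mean}
Under {\rm(H1)}, for every $y\in\R^d$,
\[
\big|\E\max_j(S_j+y_j)-\E\max_j(Z_j+y_j)\big|\leq C\tau\log d .
\]
When $\alpha=\infty$, one can take $C=80$.
\end{theo}

The next two theorems bound $\rho$. The first gives the exact range of dimensions,
and the second gives the rate.

\begin{theo}[Dependence on the dimension]\label{th-dim}
Under {\rm(H1)} and {\rm(H2)},
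\[
\rho\leq C\sqrt\delta
=C\Big(\frac{B^2(\log n)^{2/\alpha}\log^3d}{n}\Big)^{1/4}.
\]
\end{theo}

\begin{theo}[Dependence on the sample size]\label{th-rate}
Under {\rm(H1)} and {\rm(H2)}, if $\tau\leq1/2$, then
\[
\rho\leq C\tau\sqrt{\log d}\;\log(d/\tau)\,\log(1/\tau).
\]
\end{theo}

In particular, if $\alpha=\infty$ and $d\geq n$, then
$\rho\leq CBn^{-1/2}\log^{3/2}d\,\log n$.

For fixed $\alpha$ and $B$, let $\rho_*(n,d)$ be the supremum of $\rho$ over all
families satisfying (H1) and (H2).

\begin{theo}[Critical dimension]\label{th-critical}
Fix $\alpha\in[1,\infty]$ and $B\geq3$. For every sequence $d_n\geq2$,
\[
\rho_*(n,d_n)\to0\quad\Longleftrightarrow\quad
(\log n)^{2/\alpha}\log^3d_n=o(n).
\]
The same holds if the supremum is restricted to identically distributed vectors.
\end{theo}

In Sections~\ref{sec-envelope} and~\ref{sec-rate}, we treat the case
$\alpha=\infty$. There, (H1) is used only in the form
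\begin{equation}\label{e-bounded}
\|\xi_i\|_\infty\leq\tau\qquad(1\leq i\leq n).
\end{equation}

\section{Proof of Theorems~\ref{th-mean} and~\ref{th-dim} for bounded summands}
\label{sec-envelope}
In this section, $\beta=64\tau$ and $\theta=16\tau$.

\begin{de}
A \emph{Gaussian value function} is a function $f(x)=\E F_\beta(x+G)$, where $G$ is
a centered Gaussian vector. We write $p=\nabla f$, $D=\diag(p)$ and $A=\nabla^2f$.
\end{de}

Such a function is smooth and convex. The vector $p(x)=\E\pi(x+G)$ is a positive
probability vector, so that $A\one=0$. Each $p_j$ is log-concave by Pr\'ekopa's
theorem. By~\eqref{e-pi}, the map $\log p$ is $(2/\beta)$-Lipschitz for the
sup-norm. We shall also use the inequality
\begin{equation}\label{e-mgf}
f(z+h)\leq f(z)+\theta\log\sum_jp_j(z)e^{h_j/\theta}.
\end{equation}
To check it, note that $F_\beta(x+h)-F_\beta(x)=\beta\log\sum_j\pi_j(x)e^{h_j/\beta}$.
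With the weights $\pi_j(x)$ fixed, this can only increase when $\beta$ is replaced
by $\theta\leq\beta$. Then take $x=z+G$ and use the concavity of the logarithm.

\subsection{The third derivative of a value function}
\begin{lemma}\label{lem-third}
For every Gaussian value function and every $h\in\R^d$,
\[
-2\|h\|_\infty AD^{-1}A\preceq\partial_hA\preceq2\|h\|_\infty AD^{-1}A .
\]
\end{lemma}
\begin{proof}
Let $v\in\R^d$. Since $\sum_jp_j=1$, the numbers $\partial_v^2p_j$ sum to zero.
Log-concavity gives $\partial_v^2p_j\leq(\partial_vp_j)^2/p_j$. Therefore
\[
\sum_j|\partial_v^2p_j|=2\sum_j(\partial_v^2p_j)_+
\leq2\sum_j\frac{(Av)_j^2}{p_j}=2(AD^{-1}A)[v].
\]
It remains to observe that $(\partial_hA)[v]=\sum_jh_j\partial_v^2p_j$.
\end{proof}

\subsection{Max-plus and min-plus envelopes}
We associate to $f$ a max-plus and a min-plus combination of translated soft maxima:
\[
f^-(x)=\sup_{z\in\R^d}\,[f(z)-F_\theta(z-x)],\qquad
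f^+(x)=\inf_{z\in\R^d}\,[f(z)+F_\theta(x-z)].
\]

\begin{lemma}\label{lem-envelope}
The maps $z\mapsto z\pm\theta\log p(z)$ are diffeomorphisms of $\R^d$, and their
inverses $z^\pm$ are $2$-Lipschitz for the sup-norm. With $p$, $A$ and $D$ evaluated
at $z^\pm(x)$, we have
\begin{equation}\label{e-envelope}
f^\pm(x)=f(z^\pm(x)),\qquad\nabla f^\pm(x)=p,\qquad
\nabla^2f^\pm(x)=A(I\pm\theta D^{-1}A)^{-1}.
\end{equation}
Moreover,
\begin{equation}\label{e-sandwich}
f-\theta\log d\leq f^-\leq f\leq f^+\leq f+\theta\log d .
\end{equation}
\end{lemma}
\begin{proof}
The map $\theta\log p$ is smooth and $\frac12$-Lipschitz, with Jacobian
$\theta D^{-1}A$. This proves the first assertion.

Let $z=z^-(x)$, so that $e^{(z_j-x_j)/\theta}=p_j(z)$. For every $h$, \eqref{e-mgf}
gives
\[
f(z+h)-F_\theta(z+h-x)=f(z+h)-\theta\log\sum_jp_j(z)e^{h_j/\theta}\leq f(z).
\]
Now let $z=z^+(x)$. By Jensen's inequality and the convexity of $f$,
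\[
f(z+h)+F_\theta(x-z-h)=f(z+h)+\theta\log\sum_jp_j(z)e^{-h_j/\theta}
\geq f(z+h)-p(z)\cdot h\geq f(z).
\]
In both cases equality holds at $h=0$, which proves the first formula
in~\eqref{e-envelope}. Differentiating it gives $(I\pm\theta AD^{-1})\nabla f^\pm=p$.
Since $AD^{-1}p=A\one=0$, the unique solution is $\nabla f^\pm=p$. A second
differentiation gives the Hessian.

The outer inequalities in~\eqref{e-sandwich} follow by taking $z=x$ in the
definitions. The inner ones hold because $z^-(x)\leq x\leq z^+(x)$ and $f$ is
nondecreasing.
\end{proof}

The main property of the envelopes is a comparison of Hessians at two different
points, with no error term.

\begin{lemma}\label{lem-hessian}
If $\|x-x'\|_\infty\leq2\tau$, then
\[
\nabla^2f^+(x)\preceq A(z^+(x')),\qquad\nabla^2f^-(x)\succeq A(z^-(x')).
\]
\end{lemma}
\begin{proof}
Fix a sign $\sigma=\pm$ and let $h=z^\sigma(x)-z^\sigma(x')$. Then
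$\|h\|_\infty\leq4\tau=\theta/4$. For $r\in[0,1]$, evaluate $p$, $A$ and $D$ at
$z^\sigma(x')+rh$, and set
\[
N=\sigma r\theta D^{-1},\qquad J=(I+NA)^{-1},\qquad H=AJ=J^TA .
\]
The inverse exists since $NA$ has operator norm at most $1/2$ for the sup-norm. The
symmetric matrix $H$ equals $A(z^\sigma(x'))$ at $r=0$ and $\nabla^2f^\sigma(x)$ at
$r=1$. Using $I-HN=J^T$, we find that its derivative in $r$ is
\[
\dot H=\dot AJ-AJ(\dot NA+N\dot A)J=J^T\dot AJ-H\dot NH .
\]
By Lemma~\ref{lem-third}, $\sigma J^T\dot AJ\preceq\frac\theta2HD^{-1}H$. On the
other hand, $|\partial_h\log p_j|\leq2\|h\|_\infty/\beta\leq1/8$, whence
\[
\sigma\dot N=\theta\diag\big((1-r\,\partial_h\log p_j)/p_j\big)
\succeq\tfrac\theta2D^{-1}.
\]
Thus $\sigma\dot H\preceq0$ on $[0,1]$.
\end{proof}

\subsection{Propagation of the envelopes}
\begin{proof}[Proof of Theorem~\ref{th-mean} under~\eqref{e-bounded}]
Let $\zeta_i\sim\mathcal N(0,\Sigma_i)$ be independent. For $s\in[0,1]$, consider
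the Gaussian value functions
\[
f_{i,s}(x)=\E F_\beta\Big(x+\sqrt{1-s}\,\zeta_i+\sum_{k>i}\zeta_k\Big).
\]
They satisfy $f_{1,0}(y)=\E F_\beta(y+Z)$, $f_{i,1}=f_{i+1,0}$ and $f_{n,1}=F_\beta$.
We claim that, for all $i$ and $x$,
\begin{equation}\label{e-step}
\E f^+_{i,1}(x+\xi_i)\leq f^+_{i,0}(x),\qquad
\E f^-_{i,1}(x+\xi_i)\geq f^-_{i,0}(x).
\end{equation}

Fix $i$ and write $f_s=f_{i,s}$, with the corresponding $p_s$, $A_s$ and $z_s^\pm$.
The heat equation reads $\partial_sf_s=-\frac12\Tr(\Sigma_iA_s)$. By the implicit
function theorem, $z_s^\pm(x)$ is of class $C^1$ in $(s,x)$. Differentiating
$z_s^\pm=x\mp\theta\log p_s(z_s^\pm)$, we obtain
\[
p_s(z_s^\pm)\cdot\partial_sz_s^\pm
=\mp\theta\frac d{ds}\big(\one\cdot p_s(z_s^\pm)\big)=0 .
\]
Hence, by~\eqref{e-envelope},
$\partial_sf_s^\pm(x)=-\frac12\Tr\big(\Sigma_iA_s(z_s^\pm(x))\big)$.

Now fix $x$ and put $\gamma(s)=(1-s)f_s^+(x)+s\,\E f_s^+(x+\xi_i)$. Then
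\[
\gamma'(s)=\E f_s^+(x+\xi_i)-f_s^+(x)-\tfrac12\Tr(\Sigma_i\bar A),
\]
where $\bar A=(1-s)A_s(z_s^+(x))+s\,\E A_s(z_s^+(x+\xi_i))$ is a deterministic
matrix. By Lemma~\ref{lem-hessian}, $\nabla^2f_s^+\preceq\bar A$ on the whole cube
of center $x$ and radius $\tau$. Since $\xi_i$ is centered, Taylor's formula gives
\[
\E f_s^+(x+\xi_i)-f_s^+(x)\leq\tfrac12\E\bar A[\xi_i]=\tfrac12\Tr(\Sigma_i\bar A).
\]
So $\gamma'\leq0$, which proves the first inequality in~\eqref{e-step}. The second
one follows from the same argument with $f^-$, $z^-$ and reversed inequalities.

By independence, we may iterate~\eqref{e-step}. Together with~\eqref{e-sandwich},
this yields
\begin{align*}
\E F_\beta(y+S)&\leq\E f^+_{n,1}(y+S)\leq f^+_{1,0}(y)
\leq\E F_\beta(y+Z)+\theta\log d,\\
\E F_\beta(y+S)&\geq\E f^-_{n,1}(y+S)\geq f^-_{1,0}(y)
\geq\E F_\beta(y+Z)-\theta\log d .
\end{align*}
Replacing $F_\beta$ by $\phi$ changes the difference of the two expectations by at
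most $\beta\log d$, and $\beta+\theta=80\tau$.
\end{proof}

\begin{proof}[Deduction of Theorem~\ref{th-dim} from Theorem~\ref{th-mean}]
This step is valid for every $\alpha$. Let $M=\phi(S-y)$ and $M'=\phi(Z-y)$. We
append a zero coordinate to each $X_i$. Theorem~\ref{th-mean} in dimension $d+1$ gives
\[
|\E(M-r)_+-\E(M'-r)_+|\leq\eta:=C\tau\log d\qquad(r\in\R).
\]
For $a\in\R$ and $h>0$, we have
\begin{equation}\label{e-quotient}
1_{\{a>h\}}\leq\frac{a_+-(a-h)_+}h\leq1_{\{a>0\}}
\leq\frac{(a+h)_+-a_+}h\leq1_{\{a>-h\}}.
\end{equation}
With~\eqref{e-nazarov}, we get
$|\Prob(M>0)-\Prob(M'>0)|\leq2\eta/h+Ch\sqrt{\log d}$. We conclude by choosing
$h^2=\eta/\sqrt{\log d}$.
\end{proof}

\section{Proof of Theorem~\ref{th-rate} for bounded summands}\label{sec-rate}
To avoid the square root lost in the last step, we apply the argument of
Lemma~\ref{lem-third} directly to a smoothed distribution function. Its partial
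derivatives are still log-concave, up to sign. Their sum is no longer constant, and
we shall need a bound on the Laplacian of this sum.

We assume~\eqref{e-bounded}, $\Sigma_{jj}=1$ and $\tau\leq1/2$. Set
\[
L=\log(d/\tau),\qquad w=K\tau L\log(1/\tau),
\]
where the absolute constant $K\geq3$ will be chosen at the end. Until then, the
constants $C$ do not depend on $K$. Note that $w\geq2\tau$ and $w\geq\tau\log d$.

\subsection{Smoothing of an orthant}
Let $F=F_\tau$ and $\pi=\nabla F$. Let $\psi(a)=(1+e^{a/w})^{-1}$ and
$\chi=-\psi'=\psi(1-\psi)/w$. Then
\begin{equation}\label{e-chi}
0<\chi\leq\frac1{4w},\qquad|(\log\chi)'|\leq\frac1w,\qquad
(\log\chi)''=-\frac{2\chi}w .
\end{equation}
We set $g=\psi(F)$ and, for $t\in[0,1]$,
\[
g_t(x)=\E g(x+\sqrt tZ),\qquad u_j=-\partial_jg_t,\qquad
U_t(x)=\sum_ju_j(x)=\E\chi(F(x+\sqrt tZ)).
\]

The function $g$ is close to the indicator of the negative orthant:
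\begin{equation}\label{e-desmooth}
|g(x)-1_{\{x\leq0\}}|\leq4wU_0(x).
\end{equation}
Indeed, $wU_0=g(1-g)$. If $x\leq0$, then $F(x)\leq w$ and $g(x)\geq1/4$. Otherwise,
$F(x)>0$ and $1-g(x)\geq1/2$.

The function $g$ is also a mixture of indicators of orthants. Since $\tau/w\leq1$,
the function $s\mapsto(1+s^{\tau/w})^{-1}$ is completely monotone. By Bernstein's
theorem, it equals $\E e^{-sT}$ for some random variable $T>0$. Take
$s=\sum_je^{x_j/\tau}$, and let $Y_j=\tau\log(\mathcal E_j/T)$, where the
$\mathcal E_j$ are standard exponential variables, independent of each other and of
$T$. We obtain
\begin{equation}\label{e-mixture}
g(x)=\Prob(x\leq Y).
\end{equation}

\subsection{A stable bound on the third derivative}
Write $u_j=e^{-\bar V_j}$ and define
\begin{equation}\label{e-Q}
Q_t=\sum_ju_j\big(\nabla\bar V_j\nabla\bar V_j^T+\nabla^2\bar V_j\big)
=2\sum_j\frac{\nabla u_j\nabla u_j^T}{u_j}-\nabla^2U_t .
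\end{equation}

\begin{lemma}\label{lem-stable}
The matrix $Q_t$ is positive semidefinite, and $\Tr(\Sigma Q_t)\leq12\,U_t/\tau^2$.
If $\|h\|_\infty\leq\tau$, then, for all $x$ and $v$,
\begin{equation}\label{e-stable}
Q_t(x+h)\preceq CQ_t(x),\qquad
\big|\nabla^2g_t(x+h)[v]-\nabla^2g_t(x)[v]\big|\leq C\tau\,Q_t(x)[v].
\end{equation}
\end{lemma}
\begin{proof}
We have $-\partial_jg=e^{-V_j}$, where $V_j(x)=\omega(F(x))-x_j/\tau$ and
$\omega(a)=a/\tau-\log\chi(a)$. By~\eqref{e-chi},
$\frac1{2\tau}\leq\omega'\leq\frac3{2\tau}$ and $0<\omega''=2\chi/w\leq\tau^{-2}$.
Hence $\|\nabla V_j\|_1\leq3/\tau$, and
\begin{equation}\label{e-V}
0\leq\nabla^2V_j[v]=\frac{\omega'(F)}\tau\Var_\pi(v)+\omega''(F)(\pi\cdot v)^2
\leq\frac3{\tau^2}\sum_k\pi_kv_k^2 .
\end{equation}
When $x$ is replaced by $x+h$, each of $\pi_k$, $\Var_\pi(v)$, $\omega'(F)$ and
$\omega''(F)$ is multiplied by at most $e^2$. In addition,
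\[
(\pi(x+h)\cdot v)^2\leq e^2\sum_k\pi_k(x)v_k^2
=e^2\big(\Var_{\pi(x)}(v)+(\pi(x)\cdot v)^2\big).
\]
Since $\omega''\leq2\omega'/\tau$, it follows that
\begin{equation}\label{e-Vstable}
|V_j(x+h)-V_j(x)|\leq3,\qquad\nabla^2V_j(x+h)\preceq C\nabla^2V_j(x).
\end{equation}

We now transfer these properties to $\bar V_j$. Let $\Gamma=(t\Sigma)^{1/2}$, and let
$\mu_x$ be the probability measure proportional to $e^{-V_j(x+\Gamma y)-|y|^2/2}dy$.
Below, the derivatives of $V_j$ are evaluated at $x+\Gamma y$. Differentiation under
the integral sign gives
\[
\nabla\bar V_j(x)=\int\nabla V_j\,d\mu_x,\qquad
\nabla^2\bar V_j(x)[v]=\int\nabla^2V_j[v]\,d\mu_x-\Var_{\mu_x}(\partial_vV_j).
\]
We express the variance by~\eqref{e-variance} and complete the square:
\begin{equation}\label{e-inf}
\nabla^2\bar V_j(x)[v]=\inf_{\varphi\in C_c^\infty}\int
\big(\nabla^2V_j[v-\Gamma\nabla\varphi]+|\nabla\varphi|^2+|\nabla^2\varphi|^2\big)\,d\mu_x .
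\end{equation}
All three terms are nonnegative, so $\nabla^2\bar V_j\succeq0$ and $Q_t\succeq0$.
By~\eqref{e-Vstable}, $d\mu_{x+h}/d\mu_x\leq e^6$. Comparing the integrals
in~\eqref{e-inf} for each $\varphi$, we get
$\nabla^2\bar V_j(x+h)\preceq C\nabla^2\bar V_j(x)$.

The choice $\varphi=0$, with~\eqref{e-V}, shows that $\nabla^2\bar V_j[h]\leq3$ and
$\Tr(\Sigma\nabla^2\bar V_j)\leq3/\tau^2$ everywhere. Since
$\Sigma[\nabla\bar V_j]\leq\|\nabla\bar V_j\|_1^2\leq9/\tau^2$, the trace bound
follows. Next, by the Cauchy--Schwarz inequality,
\[
|\partial_v\bar V_j(x+h)-\partial_v\bar V_j(x)|^2
\leq\int_0^1\nabla^2\bar V_j(x+rh)[h]\;\nabla^2\bar V_j(x+rh)[v]\,dr
\leq C\nabla^2\bar V_j(x)[v].
\]
As $u_j(x+h)\leq e^3u_j(x)$, this proves the first inequality in~\eqref{e-stable}.

Finally, $\partial_v^2u_j=u_j\big((\partial_v\bar V_j)^2-\nabla^2\bar V_j[v]\big)$, so
that
\[
|\partial_h\partial_v^2g_t|\leq\tau\sum_j|\partial_v^2u_j|\leq\tau Q_t[v].
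\]
We integrate this along the segment from $x$ to $x+h$ and use the first inequality.
\end{proof}

\subsection{The Laplacian of the density of a Gaussian maximum}
\begin{lemma}\label{lem-ridge}
Let $\Sigma$ be positive definite with unit diagonal. Let $\Phi(y)=\Prob(Z\leq y)$ and
$\Lambda=\sum_k\partial_k\Phi$. For every $R\geq1$ and $y\in\R^d$,
\[
-\Delta_\Sigma\Lambda(y)\leq\Lambda(y)+CR^3\int_0^{1/R}\Lambda(y+s\one)\,ds
+d^2Re^{-R^2/2}.
\]
\end{lemma}
\begin{proof}
We have
\[
\partial_k\Phi(y)=\frac{e^{-y_k^2/2}}{\sqrt{2\pi}}\;
\Prob\big(Z_l-\Sigma_{kl}Z_k\leq y_l-\Sigma_{kl}y_k\text{ for all }l\neq k\big).
\]
The second factor is constant when $y$ moves in the direction of the $k$th column of
$\Sigma$. Hence $\sum_l\Sigma_{kl}\partial_{kl}\Phi=-y_k\partial_k\Phi$. Consequently,
\[
\Delta_\Sigma\Phi=-\sum_ky_k\partial_k\Phi,\qquad
\partial_k\Lambda=-y_k\partial_k\Phi+\sum_{l\neq k}(1-\Sigma_{kl})\partial_{kl}\Phi .
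\]
We differentiate the first identity in the direction $\one$, insert the second one,
and discard the nonpositive term $-\sum_ky_k^2\partial_k\Phi$:
\begin{equation}\label{e-ridges}
-\Delta_\Sigma\Lambda=\Lambda+\sum_ky_k\partial_k\Lambda
\leq\Lambda+\sum_{k<l}(y_k+y_l)(1-\Sigma_{kl})\partial_{kl}\Phi .
\end{equation}

Write $Z_k=a_k\cdot G$, where $G$ is standard Gaussian in $\R^d$ and the $a_k$ are
linearly independent unit vectors. Let $P=\{x:a_k\cdot x\leq y_k\text{ for all }k\}$.
Fix $k<l$. Let $\vartheta\in(0,\pi)$ be the angle between $a_k$ and $a_l$, and let $b$
be the point of their linear span such that $a_k\cdot b=y_k$ and $a_l\cdot b=y_l$. The
face of $P$ on which these two constraints are tight has relative interior $b+\Omega$,
where $\Omega$ lies in the orthogonal complement of the span. Let $q$ be the standard
Gaussian measure of $\Omega$ in that complement, and set
\[
m_{kl}=\vartheta\,q\,\frac{e^{-|b|^2/2}}{2\pi}.
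\]
Conditioning on $(Z_k,Z_l)$ shows that
$\partial_{kl}\Phi=m_{kl}/(\vartheta\sin\vartheta)$. Moreover,
$y_k+y_l=(a_k+a_l)\cdot b\leq2|b|\cos(\vartheta/2)$. Therefore the term $(k,l)$
of~\eqref{e-ridges} is at most
\[
2|b|\cos(\vartheta/2)\,\frac{1-\cos\vartheta}{\vartheta\sin\vartheta}\,m_{kl}
=\frac{2\sin(\vartheta/2)}\vartheta\,|b|\,m_{kl}\leq|b|\,m_{kl}.
\]
The pairs with $|b|>R$ thus contribute at most $d^2Re^{-R^2/2}$ in total.

For a pair with $|b|\leq R$, consider the points $x+v$, where $x\in b+\Omega$ and $v$
is a positive combination of $a_k$ and $a_l$ with $|v|\leq1/R$. The vectors $v$ fill a
sector of area $\vartheta/(2R^2)$, on which $|b+v|^2\leq|b|^2+3$. So these points form
a set of Gaussian measure at least $e^{-3/2}m_{kl}/(2R^2)$. The projection of $x+v$
onto $P$ is $x$. Hence the sets attached to different pairs are disjoint, and they do
not meet $P$. They all lie within distance $1/R$ of $P$. Summing over these pairs, we get
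\[
\sum|b|\,m_{kl}\leq CR^3\big(\Phi(y+\one/R)-\Phi(y)\big)
=CR^3\int_0^{1/R}\Lambda(y+s\one)\,ds .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem-trace}
Let $R=\sqrt{6L}$. For $\tau^2\leq t\leq1$ and $x\in\R^d$,
\[
t\Tr(\Sigma Q_t(x))\leq CL\Big(U_t(x)+R\int_0^{1/R}U_t(x-s\sqrt t\,\one)\,ds\Big)+C .
\]
\end{lemma}
\begin{proof}
We bound the two terms on the right of~\eqref{e-Q}. With the notation of the proof of
Lemma~\ref{lem-stable}, Gaussian integration by parts shows that the barycenter of
$\mu_x$ is $m=\Gamma\nabla u_j/u_j$. Since $e^{-V_j}\leq1/\tau$, the density of $\mu_x$
with respect to the standard Gaussian measure is at most $1/(\tau u_j)$. By Jensen's
inequality,
\[
|m|^2\leq\log\int e^{m\cdot y}d\mu_x(y)\leq\frac{|m|^2}2+\log\frac1{\tau u_j}.
\]
Using $u\log\frac1{\tau u}=Lu+u\log\frac1{du}\leq Lu+\frac1d$, we deduce that
\[
t\sum_j\frac{\Sigma[\nabla u_j]}{u_j}\leq2\sum_ju_j\log\frac1{\tau u_j}\leq2LU_t+2 .
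\]

Suppose first that $\Sigma$ is positive definite. By~\eqref{e-mixture},
$U_t(x)=t^{-1/2}\E\Lambda((Y-x)/\sqrt t)$. Lemma~\ref{lem-ridge} then gives
\[
-t\Delta_\Sigma U_t(x)\leq U_t(x)+CR^3\int_0^{1/R}U_t(x-s\sqrt t\,\one)\,ds
+t^{-1/2}d^2Re^{-R^2/2}.
\]
The last term is at most $R\tau^2/d\leq1$. Both sides are continuous in $\Sigma$,
because $\chi(F)$ and its derivatives are bounded and continuous. The inequality
therefore extends to a singular $\Sigma$, which is the limit of
$(1-\epsilon)\Sigma+\epsilon I$.
\end{proof}

\subsection{Interpolation}
\begin{proof}[Proof of Theorem~\ref{th-rate} under~\eqref{e-bounded}]
For $y\in\R^d$ and $t\in[0,1]$, let $W=\sqrt{1-t}\,S-y$ and $\Theta_y(t)=\E g_t(W)$.
Thus $\Theta_y(0)=\E g(S-y)$ and $\Theta_y(1)=\E g(Z-y)$. Define the finite quantities
\[
\mathcal D=\sup_{t,y}|\Theta_y(t)-\Theta_y(1)|,\qquad
\mathcal A=\sup_{t,y}\E U_t(W).
\]
We shall bound each of them in terms of the other.

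Let $W_i=W-\sqrt{1-t}\,\xi_i$, which is independent of $\xi_i$. Since
$\E[\nabla g_t(W_i)\cdot\xi_i]=0$, we have, for $0<t<1$,
\[
2\Theta_y'(t)=\sum_i\Big(\E\Tr(\Sigma_i\nabla^2g_t(W))
-\int_0^1\E\,\nabla^2g_t(W_i+r\sqrt{1-t}\,\xi_i)[\xi_i]\,dr\Big).
\]
If both Hessians were evaluated at $W_i$, the $i$th summand would vanish by
independence. We apply the second inequality of~\eqref{e-stable} at $W_i$, then
independence, then the first inequality:
\[
|\Theta_y'(t)|\leq C\tau\sum_i\E\Tr(\Sigma_iQ_t(W_i))
\leq C\tau\sum_i\E\Tr(\Sigma_iQ_t(W))=C\tau\,\E\Tr(\Sigma Q_t(W)).
\]
The last expectation is at most $12\mathcal A/\tau^2$ by Lemma~\ref{lem-stable}. For
$t\geq\tau^2$, it is at most $CL(\mathcal A+1)/t$ by Lemma~\ref{lem-trace}.
Integrating in $t$, we obtain
\begin{equation}\label{e-D}
\mathcal D\leq C\tau L\log(1/\tau)(\mathcal A+1)=\frac CK\,w(\mathcal A+1).
\end{equation}

Conversely, \eqref{e-chi} implies that $U_t(x+s\one)\geq U_t(x)/e$ for
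$0\leq s\leq w$. Hence $wU_t(x)\leq e\,(g_t(x)-g_t(x+w\one))$. We take $x=W$ and
expectations, and compare both terms with their values at $t=1$. By~\eqref{e-mixture}
and~\eqref{e-nazarov}, $\Theta_y(1)-\Theta_{y-w\one}(1)\leq Cw\sqrt{\log d}$. Thus
\begin{equation}\label{e-A}
w\mathcal A\leq2e\,\mathcal D+Cw\sqrt{\log d}.
\end{equation}

We now fix $K$ large enough. Then \eqref{e-D} and~\eqref{e-A} give
$\mathcal A\leq C\sqrt{\log d}$ and $\mathcal D\leq Cw\sqrt{\log d}$. Both
$\E U_0(S-y)$ and $\E U_0(Z-y)=U_1(-y)$ are at most $\mathcal A$. By~\eqref{e-desmooth},
\[
|\Prob(S\leq y)-\Prob(Z\leq y)|\leq\mathcal D+8w\mathcal A\leq Cw\sqrt{\log d}.\qedhere
\]
\end{proof}

\section{Unbounded summands and lower bounds}\label{sec-tails}
\subsection{Reduction to bounded summands}
Let $1\leq\alpha<\infty$. We truncate each coordinate separately, at a level which does
not depend on $d$. Let $X'_{ij}$ be the variable
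$X_{ij}1_{\{|X_{ij}|\leq B(2\log n)^{1/\alpha}\}}$ minus its mean, and let
$X''_{ij}=X_{ij}-X'_{ij}$. This splits $S$ as $S'+S''$. Let $(Z',Z'')$ be a centered
Gaussian vector with the covariance of $(S',S'')$, so that we may take $Z=Z'+Z''$. The
summands of $S'$ are bounded by $4\tau$ in the sup-norm.

By (H1), $\E e^{|X_{ij}|/B}\leq2e$, and the truncation level is exceeded with
probability at most $2/n^2$. The Cauchy--Schwarz inequality gives
$\E|X''_{ij}|^k\leq k!\,(C_0B)^k/n$ for all $k\geq2$, with $C_0$ absolute. Expanding
the exponential, we get
\[
\E\exp\Big(\pm\frac{\sqrt n\,S''_j}{2C_0B}\Big)\leq\Big(1+\frac1{2n}\Big)^n\leq2,
\qquad\Var(S''_j)\leq\frac{2C_0^2B^2}n .
\]
Since $B/\sqrt n\leq\tau$, both $T=S''$ and $T=Z''$ satisfy
$\E e^{|T_j|/(C\tau)}\leq4$ for all $j$. Therefore
\begin{equation}\label{e-rest}
\E\|T\|_\infty\leq C\tau\log d,\qquad
\Prob\big(\|T\|_\infty>C\tau\log(d/\tau)\big)\leq4\tau .
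\end{equation}

Theorem~\ref{th-mean} follows from the first bound in~\eqref{e-rest} and the bounded
case applied to $S'$. As shown in Section~\ref{sec-envelope}, it implies
Theorem~\ref{th-dim}.

For Theorem~\ref{th-rate}, we may assume that $\tau$ is below an absolute constant,
since the claim is otherwise trivial. Then $\Var(S'_j)\geq1/4$, and the bounded case
applies to $2S'$. Let $\rho'$ be the corresponding error, and let
$h=C\tau\log(d/\tau)$ be as in~\eqref{e-rest}. Then
\[
\Prob(S\leq y)\leq\Prob(S'\leq y+h\one)+4\tau
\leq\Prob(Z\leq y+2h\one)+\rho'+8\tau .
\]
The analogous lower bound holds with $-h$ in place of $h$. We conclude
by~\eqref{e-nazarov}.\qed

\subsection{Optimality of Theorem~\ref{th-mean}}\label{subsec-example}
Let $1\leq m\leq n$. Let $\eta_1,\dots,\eta_n$ be independent vectors of $\R^m$. Each
of them takes each of the $2m$ values $\pm e_1,\dots,\pm e_m$ with probability
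$1/(8n)$, and is zero otherwise. Their sum has covariance $I/4$. If $G$ is standard
Gaussian in $\R^m$, then
\begin{equation}\label{e-gap}
\Big\|\sum_i\eta_i\Big\|_1\leq\#\{i:\eta_i\neq0\}\sim
\operatorname{Bin}\Big(n,\frac m{4n}\Big),\qquad
\E\|G/2\|_1=\frac m{\sqrt{2\pi}} .
\end{equation}
Take $X_i=(B\,\sigma\cdot\eta_i)_{\sigma\in\{-1,1\}^m}$, so that $d=2^m$ and
$\alpha=\infty$. The expected maxima of $S$ and $Z$ differ by at least
$(\frac1{\sqrt{2\pi}}-\frac14)\tau m\geq\frac15\tau\log d$. For bounded coordinates,
Theorem~\ref{th-mean} is thus optimal up to the constant.

\subsection{Proof of Theorem~\ref{th-critical}}
The condition is sufficient by Theorem~\ref{th-dim}. To prove that it is necessary, we
add the previous example to a maximum with small fluctuations.

Suppose that $\rho_*(n,d_n)\to0$, while $(\log n)^{2/\alpha}\log^3d_n\geq c_0n$ along a
subsequence, for some $c_0>0$. We work along this subsequence, and set
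\[
m=\Big\lfloor\tfrac12\big(c_0n(\log n)^{-2/\alpha}\big)^{1/3}\Big\rfloor,\qquad
\lambda=(\tfrac12\log n)^{1/\alpha},\qquad a_m=\sqrt{2m\log2}.
\]
Then $m\to\infty$, $4^m\leq d_n$, and $a_m\lamb}{}da m/\sqrt n$ tends to some
$c\in(0,\infty)$. Since coordinates may be repeated, $\rho_*$ is nondecreasing in $d$.

Let $\varepsilon_{ij}$, for $i\leq n$ and $j\leq2^m$, be independent uniform signs,
independent of the $\eta_i$. Let $M_1=\max_jn^{-1/2}\sum_i\varepsilon_{ij}$, and let
$M_1'$ be the maximum of $2^m$ independent standard normal variables. Classically,
there are constants $b_m$ such that $a_m(M_1'-b_m)$ converges in law to the Gumbel
distribution, whose distribution function is $\mathcal G(r)=\exp(-e^{-r})$. The vectors
$(\varepsilon_{ij})_j$ satisfy (H1) and (H2). By our assumption on $\rho_*$, the
variable $a_m(M_1-b_m)$ has the same limit.

Now consider the identically distributed vectors of dimension $4^m$ given by
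\[
X_{i,(j,\sigma)}=\varepsilon_{ij}+\lambda\,\sigma\cdot\eta_i,\qquad
j\leq2^m,\quad\sigma\in\{-1,1\}^m .
\]
They satisfy (H2). If $\alpha<\infty$, then
$\E\exp(|\lambda\,\sigma\cdot\eta_i|^\alpha)\leq1+m/(4\sqrt n)\leq2$ for large $n$. By
the triangle inequality for the Orlicz norm, (H1) holds with $B=3$. It also holds if
$\alpha=\infty$, since then $\lambda=1$. For these vectors,
\[
\phi(S)=M_1+\frac\lambda{\sqrt n}\Big\|\sum_i\eta_i\Big\|_1,\qquad
\phi(Z)=M_1'+\frac\lambda{\sqrt n}\|G/2\|_1 .
\]
By~\eqref{e-gap} and the law of large numbers,
\[
\liminf\Prob(\phi(S)\leq b_m)\geq\mathcal G(-c/4)>\mathcal G(-c/\sqrt{2\pi})
=\lim\Prob(\phi(Z)\leq b_m).
\]
This contradicts $\rho_*(n,d_n)\to0$. Only identically distributed vectors were
used.\qed

\section{Applications}\label{sec-appl}
\subsection{The multiplier bootstrap}
In practice $\Sigma$ is unknown. Let $\varepsilon_1,\dots,\varepsilon_n$ be independent
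uniform signs, independent of the data $X$. Let $\bar X$ be the sample mean, and put
$S^*=n^{-1/2}\sum_i\varepsilon_i(X_i-\bar X)$. For an unrestricted covariance, the
guarantees of~\cite{DZ20,CCKK22} require $\log^5d=o(n)$.

\begin{theo}\label{th-boot}
Assume {\rm(H1)} with $\alpha=\infty$, and $\Sigma_{jj}=1$. If $B^2\log^3d=o(n)$, then
\[
\sup_r\big|\Prob(\phi(S^*)\leq r\mid X)-\Prob(\phi(S)\leq r)\big|\to0
\quad\text{in probability.}
\]
\end{theo}
\begin{proof}
We have $\delta\to0$ and $B\geq1$. Let $\tilde S=\sum_i\varepsilon_i\xi_i$.
Theorem~\ref{th-mean} applies to $\tilde S$ as well as to $S$. It shows that
$\E\|S\|_\infty$ and $\E\|\tilde S\|_\infty$ are at most $C\sqrt{\log d}$. Since
$S^*-\tilde S=-n^{-1}(\sum_i\varepsilon_i)S$, we also have
$\E\|S^*-\tilde S\|_\infty\leq C\tau\sqrt{\log d}$.

Fix $r$ and let $k(x)=(\phi(x)-r)_+$. Put $H=\E[k(\tilde S)\mid X]$ and
$H_i=\E[k(\tilde S-\varepsilon_i\xi_i)\mid X]$. The function $k$ is convex and
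$1$-Lipschitz for the sup-norm, so $0\leq H-H_i\leq\tau$. Using a subgradient of $k$ at
$\tilde S$, we get $\sum_i(H-H_i)\leq\E[\|\tilde S\|_\infty\mid X]$. By the Efron--Stein
inequality,
\[
\Var H\leq\sum_i\E(H-H_i)^2\leq C\tau\sqrt{\log d}.
\]
Moreover, $|\E H-\E k(Z)|\leq C\tau\log d$ by Theorem~\ref{th-mean}. Hence
\[
\E\big|\E[k(S^*)\mid X]-\E k(Z)\big|\leq C\sqrt{\delta/\log d}.
\]
We apply~\eqref{e-quotient} and~\eqref{e-nazarov} with $h=\delta^{1/4}/\sqrt{\log d}$.
This gives, for every $r$,
\[
\E\big|\Prob(\phi(S^*)\leq r\mid X)-\Prob(\phi(Z)\leq r)\big|\leq C\delta^{1/4}.
\]
We use this at the quantiles of $\phi(Z)$ of orders $1/N,\dots,(N-1)/N$. By
monotonicity, the expected supremum over $r$ is at most $CN\delta^{1/4}+1/N$, for every
$N$. Finally, Theorem~\ref{th-dim} allows us to replace $Z$ by $S$.
\end{proof}

\subsection{Ground states of spin glasses}
Consider the Sherrington--Kirkpatrick energy $m^{-1/2}\sum_{k<l}J_{kl}\sigma_k\sigma_l$
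on $\{-1,1\}^m$. Assume that the couplings $J_{kl}$ are independent and centered, with
variance one, and that $|J_{kl}|\leq B$. Then~\eqref{e-bounded} holds with
$\tau=B/\sqrt m$ and $d=2^m$. By Theorem~\ref{th-mean}, the expected ground state energy
per spin is within $56B/\sqrt m$ of its value for Gaussian couplings. The direct use of
Lindeberg's method~\cite{Cha05} gives $O(m^{-1/6})$.

\subsection{Discussion}
Theorem~\ref{th-critical} settles the range of dimensions for each tail condition (H1).
The rate is determined only up to logarithmic factors. For bounded coordinates and
$d\geq n$, Theorem~\ref{th-rate} exceeds the conjecturally optimal order $\delta$ by a
factor $\log n$, as does the bound of~\cite{CCK23} in the nondegenerate case. This factor
comes from the integral of $dt/t$ in~\eqref{e-D}. The envelopes of
Section~\ref{sec-envelope} avoid such an integral for expected maxima, but we have not
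been able to adapt them to distribution functions. Whether $\rho\leq C\delta$ holds in
general is left open.

\end{document}
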